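\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Random Matrix Games without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large zero-sum games with independent, identically distributed payoffs. For every payoff law of finite variance and every aspect ratio, we determine the limits of the value, of the fraction of actions in use, and of the distribution of their weights. This proves a prediction made by Berg and Engel in 1998. For nearly square games whose payoffs have all moments, we also find the fluctuations, which were known for symmetric laws. For atomless laws, the number of actions in use is asymptotically normal with variance $n/8$, whatever the skewness $\kappa$ of the payoffs. The value is asymptotically normal as well, but it is displaced by $-2\kappa/(3n)$, an amount comparable to its standard deviation. The main new step is a delocalization estimate for optimal strategies.
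\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Games with random payoffs have been studied since the 1960s; see \cite{CM} for the history. Let $A$ be an $m\times n$ matrix of independent copies of a random variable $\xi$. Throughout, $\E\xi=0$ and $\E\xi^2=1$, which is only a normalization. The value of the game is
\[
v=\max_{x}\min_{y}\,x^TAy=\min_{y}\max_{x}\,x^TAy,
\]
where $x\in\R^m$ and $y\in\R^n$ range over probability vectors. If $\xi$ has no atoms, then almost surely the optimal strategies are unique and their supports have the same size $K$.

\begin{problem}
\label{prob:1}
How are the value $v$ and the support size $K$ distributed in a large game, and which features of the payoff law do they depend on?
\end{problem}

\begin{example}
\label{ex:two}
Let $m=n=2$, and let $\xi$ be atomless. Then $K=1$ exactly when some entry is largest in its column and smallest in its row. This happens for $16$ of the $24$ orderings of the entries, so $P(K=1)=2/3$ for every such law. \qed
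\end{example}

Most of what is known about Problem~\ref{prob:1} concerns symmetric laws. For continuous symmetric laws, Cover \cite{Cover} showed that $P(v>0)$ is the probability of at least $n$ heads in $m+n-1$ fair coin tosses. Faris and Maier \cite{FM} ran simulations for $m=n$, which suggested that $v$ has order $1/n$ and that $K$ is roughly binomial. For Gaussian payoffs, Jonasson \cite{Jonasson} proved that $\E K\sim n/2$, and Cosson and Massouli\'e \cite{CM} confirmed the order of $v$. The square symmetric case was recently settled by Zhou \cite{Zhou}, whose results include the following.

\begin{theorem}[Zhou]
\label{thm:zhou}
If $\xi$ is symmetric and $m=n$, then $(K-n/2)/\sqrt{n/8}$ and $2nv/\pi$ converge in distribution to independent standard normal variables.
\end{theorem}

Here we treat laws that need not be symmetric and matrices that need not be square. Let $Z$ be standard normal, with density $\phi$ and distribution function $\Phi$, and put
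\[
Q(t)=P(Z>t),\qquad M(t)=\E(Z-t)_+,\qquad \Psi(t)^2=\E(Z-t)_+^2 .
\]
Write $\mu_t$ for the law of $(Z-t)_+/\Psi(t)$. For each $\rho>0$, the equations
\begin{equation}
\label{eq:rs}
\rho\,Q(r)=Q(s),\qquad \Psi(r)^2\Psi(s)^2=Q(r)Q(s)
\end{equation}
have a unique solution $(r,s)$; see Lemma~\ref{lem:rs}. Let $w=r\Psi(s)/M(s)$. For $y\in\R^n$, let $\mu[y]$ be the empirical distribution of the coordinates of $\sqrt n\,y$, and let $\hat y=y/\|y\|$, where the norm is Euclidean. We denote the quadratic Wasserstein distance by $W_2$.

\begin{theorem}
\label{thm:lln}
Suppose $m/n\to\rho\in(0,\infty)$. Then, in probability and uniformly over all optimal strategies $x$ and $y$,
\[
\sqrt n\,v\to w,\qquad W_2(\mu[\hat x],\mu_r)\to0,\qquad W_2(\mu[\hat y],\mu_s)\to0,
\]
and the supports of $x$ and $y$ have $(Q(s)+o(1))n$ elements. In the three displayed limits, a deviation of fixed size has probability exponentially small in $n$.
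\end{theorem}

Up to notation, these are the limits that Berg and Engel \cite{BE} derived with the replica method and asserted to depend on two moments only. At the next order, the third moment appears.

\begin{theorem}
\label{thm:clt}
Suppose $\xi$ has finite moments of all orders, and let $\kappa=\E\xi^3$. If $(m-n)/\sqrt n\to\lambda\in\R$, then
\[
nv\;\longrightarrow\;\mathcal N\Big(\frac{\pi\lambda}{2\sqrt2}-\frac{2\kappa}{3},\ \frac{\pi^2}{4}\Big)
\]
in distribution. If $\xi$ is also atomless, then, jointly with this convergence,
\[
\frac1{\sqrt n}\Big(K-\frac{mn}{m+n}\Big)\;\longrightarrow\;\mathcal N\Big(0,\frac18\Big),
\]
and the two limits are independent.
\end{theorem}

In particular, Cover's formula does not extend to skewed laws, even asymptotically. It is replaced by the following.

\begin{corollary}
\label{cor:cover}
If $\xi$ has all moments and $(m-n)/\sqrt n\to\lambda$, then
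\[
P(v>0)\to\Phi\Big(\frac{\lambda}{\sqrt2}-\frac{4\kappa}{3\pi}\Big).
\]
\end{corollary}

\begin{example}
A large square game with standard exponential payoffs has value above the mean payoff with probability close to $\Phi(-8/(3\pi))\approx0.198$. If the payoffs are $1$ with probability $p$ and $0$ otherwise, the value is asymptotically normal with center $p-2(1-2p)/(3n)$ and standard deviation $\pi\sqrt{p(1-p)}/(2n)$. \qed
\end{example}

As in \cite{Zhou}, the two normal variables come from the sum and the difference of the probabilities that a new row and a new column leave the equilibrium intact. For a skewed law, these probabilities contain terms proportional to $\sum_i\hat x_i^3$ and $\sum_j\hat y_j^3$. These sums must be known up to $o(n^{-1/2})$. Theorem~\ref{thm:lln} does not give this precision, since it cannot detect a single coordinate of size $n^{-1/6}$. We close the gap in Section~\ref{sec:deloc}. The argument there is a conic version of the method of Rudelson and Vershynin \cite{RV} for eigenvectors, and it is iterated over a sequence of scales. Section~\ref{sec:remaining} lists the cases of Problem~\ref{prob:1} that we leave open.

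\section{Matrix Games}
\label{sec:games}

This section contains the exact identities and the standard inequalities that we need. The letters $c$ and $C$ denote positive constants that do not depend on the size of the game. We write $\one$ for the all-ones vector, $\boldsymbol\xi$ for a vector of fresh independent copies of $\xi$, and $A_j$ for the $j$-th column of $A$.

\subsection{The Core of a Game}

Outside an algebraic hypersurface of matrices, a game has unique optimal strategies, their supports have equal size, and every unused action is strictly worse than the value; see \cite{BKS} and \cite[Section 2]{CM}. To cover laws with atoms, let $B$ be an independent standard Gaussian matrix. Almost surely, $A+\eta B$ avoids the hypersurface for all small $\eta>0$. Its supports $I$ and $J$ are determined by the signs of finitely many rational functions of $\eta$, so they are constant for small $\eta$.

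We call the restriction of $(A,B)$ to $I\times J$ the \emph{core} of the game and set $K=|I|=|J|$. For atomless laws, this agrees with the earlier definition. Unless stated otherwise, $x$ and $y$ denote the limits of the optimal strategies as $\eta\downarrow0$. They are optimal for $A$.

Let $\alpha$ be the conditional probability, given the core, that a new random row is strictly worse than the value for all small $\eta$. Define $\beta$ in the same way for a new column. With
\[
a=v/\|y\|,\qquad b=v/\|x\|,
\]
we have
\begin{equation}
\label{eq:sandwich}
\begin{aligned}
P(\boldsymbol\xi\cdot\hat y<a)&\le\alpha\le P(\boldsymbol\xi\cdot\hat y\le a),\\
P(\boldsymbol\xi\cdot\hat x>b)&\le\beta\le P(\boldsymbol\xi\cdot\hat x\ge b),
\end{aligned}
\end{equation}
where the probabilities refer to $\boldsymbol\xi$ only.

\subsection{Averaging over Permutations}

Summing over the possible positions of the core relates games of different sizes. One-sided identities of this kind, and the resulting concentration bounds, are familiar in scenario optimization; see Campi and Garatti \cite{CG}. Subscripts indicate the size of the game.

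\begin{lemma}
\label{lem:ratio}
Let $\mathcal E$ be a set of cores of size at most $\min(m,n)$. For integers $k,l\ge0$,
\[
P_{m+k,n+l}(\mathcal E)=\E_{m,n}\bigg[\one_{\mathcal E}\prod_{i=1}^k\frac{\alpha}{1-K/(m+i)}\prod_{j=1}^l\frac{\beta}{1-K/(n+j)}\bigg].
\]
Moreover, for $0<\eps<1$,
\begin{equation}
\label{eq:tail}
P_{m,n}\big(|\alpha-1+K/m|>\eps\big)\le2(1+\eps/2)^{-\lfloor\eps m/2\rfloor},
\end{equation}
and the same holds with $(\beta,n)$ in place of $(\alpha,m)$.
\end{lemma}

\begin{proof}
A given $d\times d$ block is the core exactly when its own optimal strategies have full support and all other rows and columns are strictly worse against them. Given the block, the conditions on the other rows and columns involve disjoint sets of entries. Let $\nu_d$ be the law of a block, restricted to the event of full support. Then
\[
P_{m,n}(\mathcal E)=\sum_d\binom md\binom nd\int_{\mathcal E}\alpha^{m-d}\beta^{n-d}\,d\nu_d .
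\]
Comparing this formula for the two sizes gives the identity.

Now let $k=\lfloor\eps m/2\rfloor$ and $l=0$. If $\alpha>1-K/m+\eps$, then each of the $k$ factors in the identity is at least $1+\eps/2$. The left side is at most $1$, which gives half of \eqref{eq:tail}. If $\alpha<1-K/m-\eps$, then $K\le m-k$, and we apply the identity with $m-k$ in place of $m$. Each factor is then at most $\alpha/(\alpha+\eps/2)\le(1+\eps/2)^{-1}$. This gives the other half.
\end{proof}

\begin{example}
If $\xi$ is atomless and $d=1$, then $\alpha$ is uniform on $[0,1]$ under $\nu_1$, and $\beta=1-\alpha$. Hence $P(K=1)=m!\,n!/(m+n-1)!$. For $m=n=2$ we recover Example~\ref{ex:two}. \qed
\end{example}

\subsection{Probabilistic Inequalities}

We use the bounded differences inequality, symmetrization and contraction \cite{BLM}, as well as the Berry--Esseen theorem and Esseen's smoothing inequality \cite[Ch.~XVI]{Feller}. We also need three further results.

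\emph{Talagrand's inequality} \cite{Talagrand}. If $f$ is a convex $1$-Lipschitz function of independent variables bounded by $L$, then $P(|f-\E f|>t)\le Ce^{-ct^2/L^2}$ for absolute constants $c$ and $C$.

\emph{Gordon's inequality} \cite{Gordon}, in the form given in \cite{TOH}. Let $G$, $g$ and $h$ have independent standard normal entries, let $\mathcal X$ and $\mathcal Y$ be compact, and let $z$ be a fixed vector. Then
\[
P\Big(\min_{y\in\mathcal Y}\max_{x\in\mathcal X}x\cdot(Gy+z)<t\Big)
\le2P\Big(\min_{y\in\mathcal Y}\max_{x\in\mathcal X}\big[x\cdot(\|y\|h+z)-\|x\|\,g\cdot y\big]\le t\Big).
\]

\emph{Lata{\l}a's inequality} \cite{Latala}. If $X$ has at most $2N$ rows and columns, with independent, identically distributed, centered entries, then its operator norm satisfies $\E\|X\|\le C\sqrt N(\E X_{11}^4)^{1/4}$.

Suppose in addition that $\E X_{11}^{80}\le C$. Then all entries are at most $N^{1/10}$ in absolute value with probability $1-O(N^{-6})$, and truncating at this level changes $\E\|X\|$ by $O(1)$. Talagrand's inequality therefore gives
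\begin{equation}
\label{eq:norm}
P\big(\|X\|>C\sqrt N(\E X_{11}^4)^{1/4}+N^{1/5}\big)=O(N^{-6}).
\end{equation}

\section{Main Results}
\label{sec:main}

\subsection{The First Order}
\label{sec:first}

We begin with the equations \eqref{eq:rs}.

\begin{lemma}
\label{lem:rs}
The system \eqref{eq:rs} has a unique solution, which is $r=s=0$ if $\rho=1$. It satisfies
\begin{equation}
\label{eq:identities}
\sqrt\rho\,\frac{Q(r)}{\Psi(r)}=\Psi(s),\qquad \sqrt\rho\,\frac{wM(r)}{\Psi(r)}=-s .
\end{equation}
Replacing $\rho$ by $1/\rho$ exchanges $r$ and $s$ and replaces $w$ by $-\sqrt\rho\,w$.
\end{lemma}

\begin{proof}
The ratio $R(t)=\Psi(t)^2/Q(t)$ is the second moment of the density proportional to $e^{-tz-z^2/2}$ on $z>0$. It thus decreases strictly from $\infty$ to $0$, and $R(0)=1$. The equation $R(r)R(s)=1$ defines $s$ as a decreasing bijective function of $r$. Along this curve $Q(s)/Q(r)$ increases from $0$ to $\infty$, which proves the first claim.

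The first identity follows at once from \eqref{eq:rs}. Since $\E Z(Z-t)_+=Q(t)$, we have $tM(t)=Q(t)(1-R(t))$. Also $\Psi(s)/\Psi(r)=\sqrt\rho/R(r)$. Therefore
\[
\sqrt\rho\,\frac{wM(r)}{\Psi(r)}=\frac{\rho Q(r)(1-R(r))}{R(r)M(s)}=\frac{Q(s)(R(s)-1)}{M(s)}=-s .
\]
The last claim follows from this identity and the symmetry of \eqref{eq:rs}.
\end{proof}

For $y\in[0,\infty)^n$, write $\bar y=n^{-1/2}\sum_jy_j$. The next result says that the column player cannot do noticeably better than $w/\sqrt n$, and can come close to it with only one distribution of weights. In the proof, the treatment of large coordinates and the Lindeberg replacement follow the pattern of Oymak and Tropp \cite{OT}. Random rounding is used as in \cite{Livshyts}.

\begin{proposition}
\label{prop:profile}
Suppose $m/n\to\rho$. For every $\eps\in(0,1)$ there are $\delta,c>0$ such that, for large $n$, the following holds with probability at least $1-e^{-cn}$. Whenever a unit vector $y\ge0$ and a number $u\le\delta$ satisfy $Ay\le(w\bar y+u)\one$, we have $u\ge-\eps$ and $W_2(\mu[y],\mu_s)\le\eps$.
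\end{proposition}

\begin{proof}
It suffices to consider $u\ge-1$. If the claim fails, then along a subsequence there is, with probability $e^{-o(n)}$, a pair $(y,u)$ with $-1\le u\le o(1)$ that satisfies the hypothesis but not the conclusion.

Fix a smooth nondecreasing function $\psi$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$. Put
\[
H(y,t)=\sum_{i=1}^m\psi\big((Ay)_i-t\big).
\]
Choose $T=T_n\to\infty$ so slowly that $T\le\log n$ and
\begin{equation}
\label{eq:slow}
T^5\,\E\big[\xi^2\min(1,|\xi|/\sqrt n)\big]\to0 .
\end{equation}

{\em Reduction to one orbit}. Round the coordinates of $y$ to neighboring multiples of $1/(T\sqrt n)$, independently and without bias. Round $w\bar y+u$ up to a multiple $t$ of $1/n$. The rounded vector $y'$ is within distance $1/T$ of $y$. The average of $H(y',t)$ over the rounding is at most
\[
C\sum_{i=1}^m\min\Big(1,\ \frac{1}{T\sqrt n}\Big(\sum_jA_{ij}^2\Big)^{1/2}\Big).
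\]
This sum does not depend on $y$. Its terms are independent and bounded, and its mean is $O(n/T)$. So it is $o(n)$ outside an event whose probability is negligible compared with our $e^{-o(n)}$. We may therefore assume that $H(y',t)=o(n)$ for some rounding $y'$.

Call a coordinate of $y'$ large if it exceeds $T/\sqrt n$. There are at most $4n/T^2$ large coordinates, and they sum to at most $4n$ grid units. Their positions and values can thus be chosen in $e^{o(n)}$ ways. The multiset of the remaining coordinates can be chosen in at most $(n+1)^{T^2+1}$ ways, and $t$ in $O(n)$ ways. Consequently there are deterministic $y^n\ge0$ and $t_n$ with the following properties. We have $\|y^n\|\to1$, the numbers $u_n=t_n-w\bar y^n$ are bounded with $\limsup u_n\le0$, and
\begin{equation}
\label{eq:bad}
u_n\le-\eps/2\quad\text{or}\quad W_2(\mu[y^n],\mu_s)\ge\eps/2 .
\end{equation}
Furthermore, if $\mathcal O$ is the orbit of $y^n$ under permutations of the set $F$ of coordinates that are not large, then $H^*=\min_{y\in\mathcal O}H(y,t_n)$ is $o(n)$ with probability $e^{-o(n)}$. One row changes $H^*$ by at most $1$. The bounded differences inequality now implies $\E H^*=o(n)$.

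{\em Gaussian replacement}. Since $|\mathcal O|\le(T^2+1)^n$, the function
\[
-T^{-1}\log\sum_{y\in\mathcal O}e^{-TH(y,t_n)}
\]
differs from $H^*$ by $o(n)$. For $j\in F$, its second and third derivatives in $A_{ij}$ are bounded by $CT^3/n$ and $CT^5/n^{3/2}$. By Taylor's formula and \eqref{eq:slow}, replacing one such entry by a standard normal variable changes its expectation by $o(1/n)$. Hence $\E H^*=o(n)$ remains true when all columns in $F$ are made Gaussian.

Let $y_F$ be $y$ with its large coordinates set to zero. We now have $Ay=Gy_F+\zeta^n$ for $y\in\mathcal O$, where $\zeta^n$ is independent of $G$ and has independent coordinates distributed as $\sum_{j\notin F}y^n_j\xi_j$. The squares of these sums are uniformly integrable, because $\xi$ is the sum of a bounded centered variable and a variable with arbitrarily small variance. Passing to a subsequence, we may assume that
\[
\|y^n_F\|\to\tau,\qquad \bar y^n\to\sigma,\qquad u_n\to u\le0,\qquad t_n\to t=w\sigma+u,
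\]
and that $\zeta^n_1$ converges in law to a centered variable $\zeta$ of variance $1-\tau^2$. The large coordinates contribute at most $4/T$ to $\bar y^n$.

By Gaussian concentration, we may also assume that $n^{-1/2}\max_{y\in\mathcal O}g\cdot y_F$ converges in probability to a constant $\Gamma\ge0$. From
\begin{equation}
\label{eq:cs}
g\cdot y_F\le(g-s\one)_+\cdot y_F+s\,\one\cdot y_F
\end{equation}
and the Cauchy--Schwarz inequality, we get $\Gamma\le\tau\Psi(s)+s\sigma$.

{\em Comparison}. At a minimizer of $H$, the vector $Gy_F+\zeta^n-t_n\one$ has norm $O_P(\sqrt n)$, and only $o_P(n)$ of its coordinates exceed any fixed positive number. The sum of its positive coordinates is therefore $o_P(n)$. So for $\mathcal X=\{x\in[0,L]^m:\|x\|\le\sqrt m\}$, with $L$ fixed,
\[
\min_{y\in\mathcal O}\max_{x\in\mathcal X}\,x\cdot(Gy_F+\zeta^n-t_n\one)=o_P(n).
\]
Let $Y=\tau Z+\zeta-t$, with $Z$ independent of $\zeta$. Let $\chi:\R\to[0,L]$ be continuous with $\E\chi(Y)^2<1$. Apply Gordon's inequality conditionally on $\zeta^n$, and bound the maximum on its right side from below by taking $x_i=\chi(\tau h_i+\zeta^n_i-t)$. The law of large numbers yields $\sqrt\rho\,\E[\chi(Y)Y]\le\Gamma$. Taking the supremum over $\chi$ and $L$ gives $\sqrt\rho\,(\E Y_+^2)^{1/2}\le\Gamma$.

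Put $X=(Z-r)_+/\Psi(r)$, so that $X\ge0$ and $\E X^2=1$. By \eqref{eq:identities},
\[
\tau\Psi(s)+s\sigma-u\sqrt\rho\,\frac{M(r)}{\Psi(r)}
=\sqrt\rho\,\E[XY]\le\sqrt\rho\,(\E Y_+^2)^{1/2}\le\Gamma\le\tau\Psi(s)+s\sigma .
\]
Since $u\le0$, we conclude that $u=0$ and that equality holds throughout. In particular, $Y$ is a constant multiple of $X$ on the event $\{Z>r\}$. As $\zeta$ is centered and independent of $Z$, this forces $\zeta=0$ and $\tau=1$.

Thus $\Gamma=\Psi(s)+s\sigma$. By \eqref{eq:cs}, the vector $y\in\mathcal O$ that maximizes $g\cdot y_F$ has inner product $1-o_P(1)$ with $(g-s\one)_+/(\Psi(s)\sqrt n)$. Both vectors have norm tending to $1$, so their distance tends to zero. Hence $W_2(\mu[y^n],\mu_s)\to0$. Together with $u=0$, this contradicts \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
Let $y$ be any optimal strategy, and put $z=\hat y$. Then $Az\le(w\bar z+u)\one$ with $u=(\sqrt n\,v-w)\bar z$, and $\bar z\le1$. Suppose the event in Proposition~\ref{prop:profile} occurs, with $\eps$ small. If $\sqrt n\,v\le w$, then $u\ge-\eps$ and $\bar z\ge M(s)/\Psi(s)-\eps$. In every case, therefore, $\sqrt n\,v\ge w-C\eps$.

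The same argument for $-A^T$, with the last claim of Lemma~\ref{lem:rs}, gives $\sqrt n\,v\le w+C\eps$. So for each $\delta>0$ we have $|\sqrt n\,v-w|\le\delta$ outside an event of exponentially small probability. Applying Proposition~\ref{prop:profile} once more, to $A$ and to $-A^T$, gives the two Wasserstein limits.

These limits imply that the largest coordinates of $\hat x$ and $\hat y$ tend to zero, and that $a\to wM(s)/\Psi(s)=r$. By \eqref{eq:sandwich} and the central limit theorem, $\alpha\to1-Q(r)$. Then \eqref{eq:tail} gives $K/n\to\rho Q(r)=Q(s)$.

It remains to count the support of an arbitrary optimal strategy $y'$. The Wasserstein limit shows that it has at least $(Q(s)-o_P(1))n$ elements. Conversely, each of its columns satisfies $x\cdot A_j=v$. Deleting a column outside $J$ does not change the core. Hence the probability that a given column lies outside $J$ and satisfies this equation is at most $\E_{m,n-1}P(\boldsymbol\xi\cdot\hat x=b)$. This tends to zero by the central limit theorem. The support of $y'$ thus has at most $K+o_P(n)$ elements. Rows are treated in the same way.
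\end{proof}

\subsection{Projections onto Cones and Delocalization}
\label{sec:deloc}

From now on, $\xi$ has all moments. For a closed convex cone $\mathcal C\subseteq\R^m$, let
\[
f_{\mathcal C}(z)=\max\{x\cdot z: x\in\mathcal C,\ \|x\|\le1\}.
\]
This is the length of the projection of $z$ onto $\mathcal C$. It is convex and $1$-Lipschitz. Define the width $\omega(\mathcal C)=\E f_{\mathcal C}(\epsilon)$, where $\epsilon$ is a vector of independent random signs.

\begin{lemma}
\label{lem:width}
Let $z$ have independent, identically distributed, centered coordinates. Then $\E f_{\mathcal C}(z)\ge\frac12\E|z_1|\,\omega(\mathcal C)$. If $|z_1|\le L$, then $\E f_{\mathcal C}(z)\le L\,\omega(\mathcal C)$.
\end{lemma}

\begin{proof}
Split the distribution of $z_i$ into an upper and a lower half at a median $q$. The conditional means of the halves are $\pm\E|z_1-q|$. Since $|q|\le\E|z_1-q|$, we have $\E|z_1-q|\ge\frac12\E|z_1|$. Jensen's inequality gives the first claim. For the second, there are independent random signs with $\E[L\epsilon_i\mid z]=z_i$, and Jensen's inequality applies again.
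\end{proof}

Let $N$ be large, and let $\mathcal S(u)$ be the set of sizes $(m,n)$ with $|m-N|\le uN$ and $|n-N|\le uN$. We always take $N^{-2/5}\le u\le\delta$, for a small constant $\delta$. Put
\[
\theta=\sum_i\hat x_i^3+\sum_j\hat y_j^3 .
\]
Call a game \emph{$u$-regular} if each of $\theta$, $|\alpha-1+K/m|$ and $|\beta-1+K/n|$ is at most $c_0u$. The constant $c_0$ is fixed by the next lemma.

\begin{lemma}
\label{lem:regular}
If $c_0$ and $\delta$ are small enough, then every $u$-regular game with size in $\mathcal S(4u)$ satisfies $|a|,|b|\le Cu$. If also $|m-n|\ge uN$, then $v$ is nonzero and has the sign of $m-n$.
\end{lemma}

\begin{proof}
By \eqref{eq:sandwich} and the Berry--Esseen theorem, $|\alpha-\Phi(a)|+|\beta-\Phi(-b)|\le C\theta$. For small $c_0$, both $m\Phi(-a)$ and $n\Phi(b)$ are thus within $uN/8$ of $K$. Subtracting, we find
\[
\Big|m\big(\Phi(a)-\tfrac12\big)+n\big(\Phi(b)-\tfrac12\big)-\frac{m-n}2\Big|\le\frac{uN}4 .
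\]
Both claims follow, because $a$ and $b$ have the sign of $v$.
\end{proof}

Let $p(u)$ be the largest probability that a game is not $u$-regular, over all sizes in $\mathcal S(4u)$. Write $\hat y_{(1)}\ge\hat y_{(2)}\ge\cdots$ for the ordered coordinates of $\hat y$.

The next lemma is the central step. By Lemma~\ref{lem:regular}, deleting a block of columns leaves the row player a wide cone of strategies that do not lose. We use this cone to test the large coordinates of $\hat y$ against the small ones.

\begin{lemma}
\label{lem:deloc}
There is a constant $C$ such that the following holds if $\delta$ is small enough. For every size in $\mathcal S(u)$, with probability at least $1-Cu^{-1}(p(u)+N^{-5})$,
\begin{equation}
\label{eq:top}
\sum_{j\le k}\hat y_{(j)}^2\le C\Big(u+\frac kN\Big)^{0.9}\qquad\text{for all }k,
\end{equation}
and the same bound holds for $\hat x$.
\end{lemma}

\begin{proof}
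We treat $\hat y$; the claim for $\hat x$ follows by considering $-A^T$. Let $\delta_1$ be a small constant, and suppose $\delta\le\delta_1/10$. Consider the scales $\ell=2^i\lceil4uN\rceil$, $i\ge0$, for which $t=\ell/N\le\delta_1$. At each scale, set
\[
L=t^{-1/100},\qquad k_\ell=\lfloor\ell/L^5\rfloor,
\]
and fix $\lfloor n/(2\ell)\rfloor$ disjoint blocks of $2\ell$ columns. Over all scales there are at most $C/u$ blocks. For a set $D$ of columns, define the cone
\[
\mathcal C_D=\{z\in[0,\infty)^m: z\cdot A_j\ge0\text{ for all }j\notin D\}.
\]

{\em The cones are wide}. Let $D$ be a block, and let $D'$ consist of $\ell$ of its columns. Keeping only $D'$ and the columns outside $D$ leaves $n-\ell\le n'$ columns, where $n'=\lceil N-3uN\rceil$. Deleting columns cannot decrease the value. By Lemma~\ref{lem:regular} for the size $(m,n')$, the remaining game therefore has positive value with probability at least $1-p(u)$. By Markov's inequality, outside an event of probability $2p(u)$ it has positive value with conditional probability at least $1/2$, given the columns outside $D$. Fix such columns.

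When the value is positive, some unit vector $z\in\mathcal C_D$ has $z\cdot A_j\ge0$ for all $j\in D'$. On the other hand, $\E(z\cdot\boldsymbol\xi)_-\ge c$ for every unit vector $z$, because $z\cdot\boldsymbol\xi$ is centered with variance one and bounded fourth moment. The supremum below is never negative, so
\[
\frac{c\ell}2\le\E\sup_{z\in\mathcal C_D,\ \|z\|\le1}\ \sum_{j\in D'}\big(\E(z\cdot\boldsymbol\xi)_--(z\cdot A_j)_-\big)\le2\sqrt\ell\;\E f_{\mathcal C_D}(h).
\]
Here $h=\ell^{-1/2}\sum_{j\in D'}\epsilon_jA_j$, and the second inequality uses symmetrization and contraction.

Given the signs, the coordinates of $h$ are independent, identically distributed and centered, and each of their moments is bounded uniformly in $\ell$. Truncate them at $L$ and center them again. The discarded part has expected norm at most $C\sqrt NL^{-100}=C\sqrt{\ell t}$. Lemma~\ref{lem:width} gives $\E f_{\mathcal C_D}(h)\le2L\,\omega(\mathcal C_D)+C\sqrt{\ell t}$. For small $\delta_1$, it follows that
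\begin{equation}
\label{eq:wide}
\omega(\mathcal C_D)\ge c\sqrt\ell/L .
\end{equation}
This holds for all blocks with probability at least $1-Cp(u)/u$.

{\em Test vectors}. Write $A=A'+A''$, where $A'$ is obtained by truncating the entries at $L$ and centering them. By \eqref{eq:norm}, with probability $1-O(N^{-5})$ we have at all scales
\begin{equation}
\label{eq:norms}
\|A\|\le C\sqrt N,\qquad\|A''\|\le C\sqrt{\ell t}+N^{1/5}.
\end{equation}
Let $S$ be a set of at most $k_\ell$ columns outside a block $D$, and let $e\in\R^n$ be a unit vector supported on $S$. Let $z=z(D,S,e)$ be a maximizer in the definition of $f_{\mathcal C_{D\cup S}}(A'e)$, chosen as a function of the columns outside $D$.

The cone $\mathcal C_{D\cup S}$ contains $\mathcal C_D$, so it satisfies the bound \eqref{eq:wide} whenever $\mathcal C_D$ does. It is also independent of $A'e$. The coordinates of $A'e$ are centered, with variance at least $1/2$ and bounded fourth moment. Thus, conditionally on a cone $\mathcal C_{D\cup S}$ that satisfies this bound, Lemma~\ref{lem:width} shows that $z\cdot A'e$ has mean at least $c\sqrt\ell/L$. Next, $z$ is independent of the submatrix $A'_D$ formed by the columns in $D$, so $\E\|(A'_D)^Tz\|\le\sqrt{2\ell}$. Apply Talagrand's inequality, first to the entries in the columns $S$ and then to those in $D$. The probability that \eqref{eq:wide} holds but one of
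\begin{equation}
\label{eq:test}
z\cdot A'e\ge c\sqrt\ell/L,\qquad\|(A'_D)^Tz\|\le2\sqrt\ell
\end{equation}
fails is at most $C\exp(-c\ell/L^4)$.

Let $S$ range over all admissible sets, and let $e$ range over a $t$-net of the unit sphere of $\R^S$. The number of pairs $(S,e)$ is at most $\exp(Ck_\ell\log(1/t))$. For small $\delta_1$, this exponent is less than half of $c\ell/L^4$. Since $\ell/L^4\ge\sqrt N$, we may assume that \eqref{eq:test} holds for all these pairs and all blocks, at a cost of $O(N^{-5})$ in probability.

{\em Testing the optimal strategy}. At a given scale, choose a block $D$ with $\|\hat y_D\|^2\le Ct$. Let $S$ consist of the positions of the $k_\ell$ largest coordinates of $\hat y$, except those in $D$. We may assume $\hat y_S\ne0$. Choose $e$ in the net within distance $t$ of $\hat y_S/\|\hat y_S\|$, and let $z=z(D,S,e)$.

By \eqref{eq:norms}, the error $\|A''\|+t\|A\|$ is a small fraction of $\sqrt\ell/L$, which is at least $N^{0.29}$. The columns outside $D\cup S$ make a nonnegative contribution to $z^TA\hat y$. Hence \eqref{eq:test} implies
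\[
z^TA\hat y\ge\frac{c\sqrt\ell}{L}\|\hat y_S\|-3\sqrt\ell\,\|\hat y_D\| .
\]
Outside an event of probability $p(u)$, our game is $u$-regular. Since $z\ge0$ and $A\hat y\le a\one$, Lemma~\ref{lem:regular} then gives
\[
z^TA\hat y\le|a|\sqrt m\le Cu\sqrt N\le C\sqrt{\ell t}.
\]
Combining the two bounds, we obtain $\|\hat y_S\|\le CL\sqrt t$. Therefore
\[
\sum_{j\le k}\hat y_{(j)}^2\le Ct^{0.98}\qquad\text{whenever }k\le Nt^{1.05}.
\]
Given $k$, use the first scale that satisfies this condition. It has $t\le C\max(u,(k/N)^{1/1.05})$, which gives \eqref{eq:top}. If there is no such scale, then $k/N$ is bounded below in terms of $\delta_1$, and \eqref{eq:top} is trivial.
\end{proof}

The lemma improves the bound on $\theta$ that it assumes, and so it can be iterated.

\begin{proposition}
\label{prop:cubes}
If $m-n=O(\sqrt n)$, then $\sqrt n\sum_i\hat x_i^3$ and $\sqrt n\sum_j\hat y_j^3$ converge in probability to $4/\sqrt\pi$.
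\end{proposition}

\begin{proof}
Take $N=n$. Under \eqref{eq:top}, the cubes of the $\lfloor uN\rfloor$ largest coordinates sum to at most $Cu^{1.35}$, and $\hat y_{(j)}^2\le CN^{-1}(N/j)^{0.1}$ for $j>uN$. Hence, for all $k$,
\begin{equation}
\label{eq:cubes}
\sum_{j\le k}\hat y_{(j)}^3\le Cu^{1.35}+CN^{-1/2}(k/N)^{0.85}.
\end{equation}
Suppose $u^{1.3}\ge N^{-2/5}$. If $\delta$ is small and $N$ is large, then \eqref{eq:cubes} and its counterpart for $\hat x$ give $\theta\le c_0u^{1.3}$. Also $\mathcal S(4u^{1.3})\subseteq\mathcal S(u)$. By \eqref{eq:tail}, the other two conditions for $u^{1.3}$-regularity fail with probability at most $C\exp(-cN^{1/5})$. Decreasing $\delta$ to absorb constants, we arrive at
\begin{equation}
\label{eq:recursion}
p(u^{1.3})+N^{-5}\le u^{-2}\big(p(u)+N^{-5}\big).
\end{equation}

Let $u_0=N^{-2/5}$ and $u_{i+1}=u_i^{1/1.3}$. Stop at the first index $d$ with $u_d>\delta^{1.3}$; then $u_d\le\delta$. We have $\theta\le\max_i\hat x_i+\max_j\hat y_j$, so Theorem~\ref{thm:lln} and \eqref{eq:tail} show that $p(u_d)$ is exponentially small. The required uniformity in the size follows by passing to subsequences along which $m/n$ converges. Since $\prod_{i\ge0}u_i^{-2}\le N^{3.5}$, the recursion \eqref{eq:recursion} gives $u_0^{-1}(p(u_0)+N^{-5})\to0$.

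By Lemma~\ref{lem:deloc}, \eqref{eq:cubes} holds for $u=u_0$ with probability tending to one. Here $u_0^{1.35}=n^{-0.54}$. The $\eps n$ largest coordinates thus contribute at most $C\eps^{0.85}+o(1)$ to $\sqrt n\sum_j\hat y_j^3$, which is the third moment of $\mu[\hat y]$. By Theorem~\ref{thm:lln}, this moment therefore converges to that of $\mu_0$, namely $\E(\sqrt2Z_+)^3=4/\sqrt\pi$. The same argument applies to $\hat x$.
\end{proof}

\subsection{Fluctuations}
\label{sec:fluct}

We now compute $\alpha$ and $\beta$ in two ways. The first is an Edgeworth expansion. It requires no smoothness of the law of $\xi$, because the weights are spread over a continuum of values.

\begin{lemma}
\label{lem:edgeworth}
Let $z=z^n\in[0,\infty)^n$ be unit vectors such that $\mu[z]\to\mu_0$ weakly and $\gamma=\sum_jz_j^3=O(n^{-1/2})$. Then, uniformly in $t$,
\[
P(\boldsymbol\xi\cdot z\le t)=\Phi(t)+\frac{\kappa\gamma}6(1-t^2)\phi(t)+o(n^{-1/2}).
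\]
\end{lemma}

\begin{proof}
Let $\chi$ be the characteristic function of $\boldsymbol\xi\cdot z$. We have $\max_jz_j=O(n^{-1/6})$ and $\sum_jz_j^4=O(n^{-2/3})$. For $|q|\le n^{1/7}$, expanding the logarithm of $\chi$ gives
\[
\Big|\chi(q)-e^{-q^2/2}\Big(1+\frac{\kappa\gamma}6(iq)^3\Big)\Big|\le Cn^{-2/3}(q^4+q^6)e^{-q^2/2}.
\]
Choose $q_0>0$ with $|\E e^{iq\xi}|\le e^{-q^2/4}$ for $|q|\le q_0$, and fix $T$. A positive proportion of the numbers $\sqrt n\,z_j$ lie between $q_0/(2T)$ and $q_0/T$. Using only the corresponding factors of $\chi$, we get $|\chi(q)|\le e^{-c(T)q^2}$ for $|q|\le T\sqrt n$. Esseen's smoothing inequality now bounds the error in the lemma by $C/(T\sqrt n)+o(n^{-1/2})$. Since $T$ is arbitrary, the claim follows.
\end{proof}

The second computation uses Lemma~\ref{lem:ratio}.

\begin{lemma}
\label{lem:UV}
If $m/n\to1$, then
\[
U=\sqrt n\,\log\frac{\alpha}{1-K/m}\qquad\text{and}\qquad V=\sqrt n\,\log\frac{\beta}{1-K/n}
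\]
converge jointly to independent standard normal variables.
\end{lemma}

\begin{proof}
Let $\mathcal E_n$ be the set of cores for which $K/n$, $\alpha$ and $\beta$ are all within $\eps_n$ of $1/2$. By Section~\ref{sec:first} and \eqref{eq:tail}, we may choose $\eps_n\to0$ so that $P_{m+k,n+l}(\mathcal E_n)\to1$, uniformly for $0\le k,l\le n^{2/3}$.

Suppose $k/\sqrt n\to t_1$ and $l/\sqrt n\to t_2$. Uniformly on $\mathcal E_n$,
\[
\sum_{i=1}^k\log\frac{1-K/m}{1-K/(m+i)}=\frac{k^2}2\Big(\frac1m-\frac1{m-K}\Big)+o(1)=-\frac{t_1^2}2+o(1),
\]
and similarly for the columns. Lemma~\ref{lem:ratio} thus gives
\[
\E_{m,n}\big[\one_{\mathcal E_n}e^{(kU+lV)/\sqrt n}\big]\to e^{(t_1^2+t_2^2)/2}.
\]
By convexity, $\E[\one_{\mathcal E_n}e^{t_1U+t_2V}]$ has the same limit for all $t_1,t_2>0$.

Tilt the law of $(U,V)$ by $\one_{\mathcal E_n}e^{U+V}$. The moment generating functions of the tilted laws converge near the origin, so these laws converge weakly to the normal law with mean $(1,1)$ and identity covariance. Undoing the tilt, we see that the law of $(U,V)$ converges vaguely to the standard normal law. The limit is a probability measure, so the convergence is weak.
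\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
All error terms are meant in probability. Since $K/n\to1/2$, Lemma~\ref{lem:UV} gives
\begin{align}
\label{eq:diff}
\alpha-\beta&=\frac{\lambda+U-V}{2\sqrt n}+o(n^{-1/2}),\\
\label{eq:sum}
\alpha+\beta&=2-K\,\frac{m+n}{mn}+\frac{U+V}{2\sqrt n}+o(n^{-1/2}).
\end{align}
The mean of $\mu_0$ is $1/\sqrt\pi$. By Theorem~\ref{thm:lln}, both $a$ and $b$ therefore equal $v\sqrt{n/\pi}\,(1+o(1))$, and both tend to zero. Proposition~\ref{prop:cubes} lets us apply Lemma~\ref{lem:edgeworth} to $\hat x$ and $\hat y$. The expansion is uniform in $t$, so it holds for strict inequalities too. By \eqref{eq:sandwich}, each of $\alpha-\frac12$ and $\frac12-\beta$ has the form
\begin{equation}
\label{eq:expansion}
\frac1{\pi\sqrt{2n}}\Big(nv\,(1+o(1))+\frac{2\kappa}3+o(1)\Big).
\end{equation}
Adding the two expressions and comparing with \eqref{eq:diff}, we see that $nv$ is bounded in probability and that
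\[
nv=-\frac{2\kappa}3+\frac{\pi}{2\sqrt2}(\lambda+U-V)+o(1).
\]
Now \eqref{eq:expansion} shows that $\alpha+\beta=1+o(n^{-1/2})$; the two terms containing $\kappa$ cancel. By \eqref{eq:sum},
\[
K=\frac{mn}{m+n}+\frac{\sqrt n}4(U+V)+o(\sqrt n).
\]
In the limit, $U-V$ and $U+V$ are independent normal variables of variance $2$. This proves the theorem, and with it Corollary~\ref{cor:cover}.
\end{proof}

\section{Remaining Cases}
\label{sec:remaining}

Theorem~\ref{thm:lln} answers Problem~\ref{prob:1} to first order for all laws of finite variance and all limiting aspect ratios in $(0,\infty)$. Theorem~\ref{thm:clt} has three restrictions.

First, its proof uses many moments, while its statement involves only three. We do not know whether a finite third moment suffices. For symmetric laws and square games, Theorem~\ref{thm:zhou} needs only the variance.

Second, for a law with atoms our proof gives the normal limit for the size of the core, that is, for the support after an infinitesimal perturbation. To transfer it to all optimal strategies, it would suffice to show that they are unique with high probability. Zhou \cite{Zhou} obtains bounds of this kind for symmetric laws. We have not proved them for skewed ones.

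Third, we have not determined the fluctuations when $m/n\to\rho\ne1$. Lemma~\ref{lem:ratio} is still available there. However, $a$ and $b$ then have nonzero limits, so the fluctuations of $\|x\|$ and $\|y\|$ enter the expansions of $\alpha$ and $\beta$ at the same order as those of $v$. These would have to be analyzed as well.

\end{document}
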